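# Spanners Need More Messages Than Edges: Lower Bounds for Networks in Which Vertices Know Their Neighbors

Claude

*Autonomous unpublished manuscript*

**Abstract**

When every vertex knows the identifiers of its neighbors, a spanning tree can be built with $\tilde O(n)$ messages of logarithmic size. We show that nothing similar holds for spanners. For every randomized polynomial-round algorithm that constructs a $(2t-1)$-spanner, the number of messages plus the size of the spanner is $\tilde\Omega(n^{1+\Omega(1/\log 2t)})$. The previous exponent was $1+1/(2t)$, which is below that of the spanner's own size bound. In particular, a spanner with $\tilde O(n)$ edges and polylogarithmic stretch requires $n^{1+\Omega(1/\log\log n)}$ messages.

The same technique shows that no broadcast algorithm uses both $\tilde O(n)$ messages and $\tilde O(Diam)$ rounds, and that constructing a BFS tree requires $\Omega(n^{3/2}/\log n)$ messages. All the bounds are unconditional and allow arbitrary computation on identifiers.

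# 1 Introduction

## 1.1 Discussion and Main Results

Elkin [7] gave a distributed fully dynamic algorithm that maintains a $(2t-1)$-spanner of expected size $O(t\cdot n^{1+1/t})$. It stabilizes in $3t$ time units and sends $O(t|E|)$ messages. He proved that the time is optimal up to a constant factor, and listed $\Omega(|E|)$ as the lower bound for messages.

A bound of $\Omega(|E|)$ is classical when vertices do not know their neighbors, or may only compare identifiers [3]. The situation is different when vertices know the identifiers of their neighbors and may compute with them. This is the $KT_1$ model. King, Kutten and Thorup [12] showed that there a spanning tree, and even a minimum one, costs only $\tilde O(n)$ messages. They use hashing, as in graph sketches [1], to cancel the edges inside a set of vertices.

Can a spanner likewise be built with about as many messages as it has edges? With messages of unbounded size, constant stretch is achievable with $n^{1+\epsilon}$ messages [5]. With messages of logarithmic size, the known constructions that save messages lose polynomial factors in distances [10, 11]. The best lower bound, due to Robinson [15], is $\tilde\Omega(n^{1+1/(2t)}/t^2)$. It is smaller than $n^{1+1/t}$ and says nothing for $t=\log n$.

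We answer the question negatively. Let $R=\lceil\log 2t\rceil$. We prove that the number of messages plus the number of spanner edges is

$$\tilde\Omega\left(n^{1+1/(2R+10)}\right).$$

Thus the exponent decays like $1/\log t$ rather than $1/t$. For every fixed $t\ge 23$, constructing a spanner of size $O(t\cdot n^{1+1/t})$ costs polynomially more messages than this size. See Table 1. Since all edges may appear at once in an empty network, the bound also applies to the quiescence message complexity of dynamic algorithms.

| | Stretch | Size | Messages |
|---|---|---|---|
| Upper bound [7] | $2t-1$ | $O(t\cdot n^{1+1/t})$ | $O(t\lvert E\rvert)$ |
| Upper bound [12] | $n-1$ | $n-1$ | $\tilde O(n)$ |
| Lower bound [15] | $2t-1$ | about $n^{1+1/t}$ | $\tilde\Omega(n^{1+1/(2t)}/t^2)$ |
| **New**, fixed $t\ge23$ | $2t-1$ | $O(t\cdot n^{1+1/t})$ | $\tilde\Omega(n^{1+1/(2R+10)})$ |
| **New** | $\mathrm{polylog}(n)$ | $\tilde O(n)$ | $n^{1+\Omega(1/\log\log n)}$ |

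Table 1: Message complexity of spanners in the $KT_1$ model with $O(\log n)$-bit messages.

We do not reach $\Omega(|E|)$, and the true exponent remains open.

## 1.2 Additional Results

**Broadcast.** Flooding takes $O(Diam)$ rounds and $O(|E|)$ messages. The algorithms of [9, 10] use $\tilde O(n^{1+\epsilon})$ messages and $\tilde O(Diam+n^{1-\epsilon})$ rounds, and [11] improves such tradeoffs further. To our knowledge, it was open whether $\tilde O(n)$ messages and $\tilde O(Diam)$ rounds can be achieved together. We show that one of the two measures must be larger by a factor of $2^{\Omega(\sqrt{\log n})}$.

**BFS trees.** We show that a BFS tree requires $\Omega(n^{3/2}/\log n)$ messages. We know of no earlier superlinear bound for general $KT_1$ algorithms. Lower bounds for BFS trees [16] and spanners [6, 8] have been studied for sketches, where each vertex speaks once or computes a linear function. Our algorithms are fully interactive.

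## 1.3 Our Techniques

Every edge is known to both of its endpoints. This is what makes cancellation possible, and it obstructs reductions from two-party communication. We use three ideas.

The first is to *silence* a few vertices, that is, to ignore the constraints that their messages impose. This costs only as much information as they communicate, and it makes their edges private to the other endpoints. Paying separately for a small set of shared vertices also appears in the one-round bounds of [2, 13].

The second is that a small group of vertices cannot tell a large pool of nearby strangers from a large pool of distant ones. This is in the spirit of the lower bounds for set disjointness [4, 14].

The third, and the main one, is a doubling construction. Suppose that a gadget hides an edge at distance $L$ from a silenced set. We attach many copies of the gadget to a common hub, and connect a few of them to a new silenced set by hidden edges. The algorithm cannot tell which copies were connected. Hence an unconnected copy also hides an edge, now at distance $2L$. Each doubling multiplies the size by a polynomial in the communication per vertex, and the errors only add up.

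## 1.4 The Structure of the Paper

Section 2 describes the model. Section 3 develops the basic lemmas and applies them to BFS trees. Section 4 is devoted to spanners, and Section 5 to broadcast.

# 2 Preliminaries

The network is an unweighted graph with identifiers $1,\dots,n$. Each vertex knows $n$, its own identifier, and its *row*, which is the set of identifiers of its neighbors. Communication is synchronous, and messages have $O(\log n)$ bits. Algorithms run for $n^{O(1)}$ rounds; some time limit is needed, because otherwise waiting can encode information. They may use a shared random string and unlimited local computation, and must succeed with probability at least $2/3$.

Each edge of a constructed subgraph is output by one of its endpoints. Complexities are expectations, maximized over inputs. An edge is *used* if some message crosses it. Logarithms are binary.

**Random inputs.** We run the algorithm on a random graph whose identifiers form an independent uniform permutation. The roles that we give to vertices are not part of the input. Two parts of the graph are *interchangeable* if exchanging their roles preserves the distribution. Our graphs are connected except with probability $n^{-\omega(1)}$. An execution has only $n^{O(1)}$ messages, so such exceptional events do not affect our estimates.

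**Tests.** The *history* of $v$ lists the messages that it sent and received, with their rounds and other endpoints. The *cost* $c(v)\ge1$ is the length of a prefix-free encoding of the history. If the algorithm sends $M$ messages, then $\mathbb E\sum_v c(v)=O((n+M)\log n)$.

Given a threshold $\kappa$, call $v$ *heavy* if $c(v)>\kappa$, and *light* otherwise. The *transcript* $\Pi$ consists of all the histories and the rows of the heavy vertices. It defines a *test* on rows for each vertex $v$.

- If $v$ is heavy, the test accepts only its true row.
- If $v$ is light, the test accepts a row if it contains all the other endpoints in the history, and if $v$, given this row and the recorded incoming messages, sends exactly the recorded outgoing ones.

Fix the identifiers and the random string. By induction on rounds, a graph produces $\Pi$ if and only if all the tests accept its rows.

**Information.** We write $KL$ for relative entropy and $TV$ for total variation distance. We use Pinsker's inequality in the form $TV\le\sqrt{KL}$. We also use *superadditivity*: if $\mu$ is a product distribution, then the relative entropies between corresponding marginals of $\nu$ and $\mu$ sum to at most $KL(\nu\|\mu)$.

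A bit with distribution $P$ has *odds* $a=P(1)/P(0)$ and *bias* $\delta(a)=|a-1|/(a+1)=|P(1)-P(0)|$. The biases of two distributions differ by at most twice their $TV$ distance. Since $\delta(a)=\tanh(|\ln a|/2)$,

$$\delta(ab)\le\delta(a)+\delta(b),\qquad \delta(a)\le\delta(ab)+\delta(b).\tag{1}$$

# 3 Hiding an Edge

## 3.1 Silencing and Relabeling

Let $\mathcal H$ be a set of vertex pairs that are edges independently with probability $1/2$, given all the other random choices. To *hide* $\mathcal H$ is to condition on all those other choices. Let $\nu$ be the distribution of the hidden bits given $\Pi$ as well. It is uniform on the assignments accepted by all the tests. For a vertex set $X$, let $\nu_X$ be uniform on the assignments accepted by the tests of the vertices outside $X$. We say that $\nu_X$ is obtained by *silencing* $X$.

**Lemma 3.1** *If every heavy vertex of $X$ lies in at most $\kappa$ hidden pairs, then $\mathbb E\,KL(\nu\|\nu_X)\le2\sum_{w\in X}\mathbb E\,c(w)$.*

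**Proof:** Let $Z(\Pi)$ and $Z_X(\Pi)$ be the fractions of assignments in the supports of $\nu$ and $\nu_X$. Then $\Pi$ has probability $Z(\Pi)$, and $KL(\nu\|\nu_X)=\log(Z_X/Z)$.

Give each $w\in X$ a *codeword*. It consists of a bit telling whether $w$ is heavy, followed by its history if it is light, or by the values of its hidden pairs if it is heavy. The length is at most $1+c(w)\le 2c(w)$. Let $\ell(\Pi)$ be the total length.

Fix an assignment and a tuple of codewords. At most one transcript has these codewords and accepts the assignment outside $X$. Indeed, it can be recomputed round by round, with the vertices of $X$ following their codewords and the others following the assignment. Kraft's inequality therefore gives $\sum_\Pi Z_X(\Pi)2^{-\ell(\Pi)}\le1$. By Jensen's inequality, $\mathbb E[\log(Z_X/Z)-\ell]\le0$. ∎

A *patch* $C$ is a set of vertices together with a set of *open* pairs, each having an endpoint in $C$. Let $Z(C)$ be the number of ways to decide which open pairs are edges so that all the tests of $C$ accept. All other pairs keep their true values. Note that $Z(C)\ge1$.

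Suppose that $p\in C$, and that $pq$ is neither an edge nor open. Let $Z(C;p,q)$ be the same count after the identifier of $q$ is added to the row of $p$. Define

$$a(C,p,q)=Z(C;p,q)/Z(C),\qquad \beta(C,p,q)=\delta(a(C,p,q)).$$

A small value of $\beta$ means that the patch would hardly notice the extra edge.

**Lemma 3.2** *Let $C$, $p$, and distinct vertices $q_1,\dots,q_N,q'_1,\dots,q'_N$ be chosen independently of the identifiers. Suppose that none of these $2N$ vertices lies in $C$, is adjacent to $C$, or lies in an open pair. Then*

$$\Big|\,\mathbb E\,\frac1N\sum_j\big(\beta(C,p,q_j)-\beta(C,p,q'_j)\big)\Big|\le2\sqrt{h/N},\qquad h=\mathbb E\sum_{v\in C}(1+\min\{c(v),\kappa\}).$$

**Proof:** Condition on everything except, for each $j$, which of the two identifiers of $q_j,q'_j$ belongs to $q_j$. These choices are independent uniform signs $\xi_j$. The identifiers and rows of the vertices of $C$ are now fixed.

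Let $S$ record which vertices of $C$ are heavy, and the histories of the others. Then $S$ determines all the tests of $C$, so the $j$th difference has the form $\xi_j\Delta_j(S)$ with $|\Delta_j|\le1$. Its expectation has absolute value at most $\mathbb E|\mathbb E[\xi_j\mid S]|\le2\sqrt{I(\xi_j;S)}$. Finally, $\sum_jI(\xi_j;S)\le H(S)$, which is at most $h$ on average. The lemma follows by concavity. ∎

The next lemma turns a small bias into a statement about the algorithm.

**Lemma 3.3** *Let $e$ be a hidden pair. If the expected bias of its bit under $\nu$, given that $e$ is absent, is at most $\theta$, then $e$ is used with probability at most $\theta$.*

**Proof:** Let $P$ be the distribution of the bit under $\nu$. If $P(0)>0$, then $e$ is unused. Hence $e$ is present and unused with probability at least

$$\mathbb E\big[P(0)\min\{1,P(1)/P(0)\}\big]\ge\tfrac12(1-2\theta),$$

because $\min\{1,a\}\ge1-2\delta(a)$. It is present with probability $1/2$. ∎

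## 3.2 Blobs

A *blob* consists of two vertex sets $U$ and $W$. Each pair in $U\times W$ is an edge independently with probability $1/2$, and $W$ has no other edges. We fix a set $X\subseteq W$ of $m$ *anchors*. For $u\in U$, let $C(u)$ be the patch with the single vertex $u$ and the open pairs $\{u\}\times X$.

Some vertices of $U$ will be given potential edges to other blobs. The remaining ones are *spare*. A vertex conditioned to have no such edge is interchangeable with the spare vertices of its blob. Lemma 3.2 and the next lemma may be applied after conditioning on events that concern only edges between blobs.

**Lemma 3.4** *Suppose that $|W|\ge5m$ and $\kappa>m$. Let $q_1,\dots,q_m$ be vertices outside $W\cup\{u\}$ that are not adjacent to $u$. Then the average of $\mathbb E\,\beta(C(u),u,q_j)$ over $j$ is $O(\sqrt{\mathbb E\,c(u)/m})$.*

**Proof:** Take $w\in W\setminus X$ and hide the $m+1$ pairs between $u$ and $X\cup\{w\}$. Let $A$ be the set of assignments accepted by the test of $u$. The codeword of $u$ from Lemma 3.1 determines $A$, and each codeword has probability at most $|A|/2^{m+1}$. Hence $\mathbb E\log(2^{m+1}/|A|)$ is at most the entropy of the codeword, which is at most $2\,\mathbb E\,c(u)$.

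Consider the uniform distribution on $A$. By superadditivity and Pinsker's inequality, the squared biases of its $m+1$ bits have expected sum at most $8\,\mathbb E\,c(u)$. By symmetry, the bit of $w$ has expected bias at most $\sqrt{8\,\mathbb E\,c(u)/m}$. When $w$ is not adjacent to $u$, this bias equals $\beta(C(u),u,w)$.

Fix $4m$ vertices of $W\setminus X$. Except with probability $e^{-\Omega(m)}$, at least $m$ of them are not adjacent to $u$. The claimed bound holds on average for the first $m$ such vertices. Lemma 3.2 transfers it to $q_1,\dots,q_m$. ∎

## 3.3 BFS Trees

**Theorem 3.5** *Constructing a BFS tree from a given source requires $\Omega(n^{3/2}/\log n)$ messages.*

**Proof:** Take two blobs $(U,W)$ and $(U',W')$, with all sides of size about $n/4$, and join the source to all of $U$. Fix $Y=\lfloor n/10\rfloor$ disjoint pairs $u_jx_j\in U\times U'$, and make each an edge with probability $1/2$. Every such edge belongs to every BFS tree. Let the algorithm end by sending a message over each tree edge. With probability $2/3-o(1)$, at least $Y/3$ of the pairs are then used.

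Set $\kappa=\infty$. By symmetry, every anchor and spare vertex has expected cost at most some $k=O((1+M/n)\log n)$. Let $\eta$ be a small constant and $m=\lceil k/\eta^2\rceil$. Suppose that $k\le\eta^2\sqrt n$.

Hide the $Y$ pairs and the open pairs of all $C(u_j)$ and $C(x_j)$, and silence both anchor sets. The resulting distribution is a product over $j$. In it, an absent pair $u_jx_j$ has odds $a(C(u_j),u_j,x_j)\cdot a(C(x_j),x_j,u_j)$. Given its absence, $u_j$ and $x_j$ are interchangeable with spare vertices. So Lemma 3.4 and (1) bound the expected bias by $O(\eta)$.

By Lemma 3.1 and superadditivity, passing to $\nu$ changes the bias by $O(\sqrt{mk/Y})=O(\eta)$ on average over $j$. By Lemma 3.3, only $O(\eta Y)$ pairs are used in expectation. For small $\eta$ this is a contradiction, so $k=\Omega(\sqrt n)$. ∎

# 4 Spanners

Fix an algorithm for $(2t-1)$-spanners, and let it end by sending a message over every edge that it outputs. Its message complexity $M$ now includes the size of the spanner.

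## 4.1 The Construction

Let $R=\lceil\log2t\rceil$ and $\eta=c_0/R$, where $c_0$ is a small absolute constant. Set

$$d=\lfloor n^{1/(R+5)}\rfloor,\qquad b=\Big\lfloor \frac{n}{2(R+2)d^{R+1}}\Big\rfloor,\qquad\kappa=2d^2 .$$

Take a complete $d$-ary tree of height $R+2$. We call its elements *nodes*, to distinguish them from the vertices of the graph.

1. Each node $\sigma$ of height $r\ge1$ owns a blob $(U_\sigma,W_\sigma)$ with anchors $X_\sigma$. Both sides have size $bd^{r-1}$. Leftover vertices join the $W$-side of the root.
2. The nodes of height $0$ are distinct vertices of the $U$-side of their parent.
3. The first child of each node is its *heir*. The *port* of a node is $p(\tau)=\tau$ at height $0$, and the port of its heir at greater heights.
4. Every non-heir node $\tau$ with a grandparent $\rho$ has its own *partner* $x_\tau\in U_\rho$. The pair $p(\tau)x_\tau$ is the *link* of $\tau$.
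5. Each such node is *active* independently with probability $\eta$. The link of an active node is an edge with probability $1/2$. All other links are absent.

Vertices of $U$-sides that are neither partners nor nodes of height $0$ are spare. Note that a vertex lies in at most one link.

At every height $r\ge1$, the $W$-sides contain $\Omega(n/R)$ vertices, and so do the spare vertices. Hence there is a number

$$\log n\le k=O(R(1+M/n)\log n)$$

that bounds the expected cost of an anchor or a spare vertex in a uniformly random blob of any given height. Put $m=\lceil k/\eta^2\rceil$. We assume that

$$d\ge2k^2/\eta^5\tag{2}$$

and derive a contradiction. Assumption (2) gives $mk/(\eta d)\le\eta^2$, $m\le d$, $1/d\le\eta^2$ and $b\ge d^3$. It also gives $\eta d\ge\log^2n$. So, except with probability $n^{-\omega(1)}$, all blobs are connected, every node of height $1,\dots,R+1$ has a child with a present link, and the graph is connected.

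## 4.2 The Stretch

For a node $\sigma$ of positive height, let $V(\sigma)$ be the union of the blobs in its subtree. The *exits* of $\sigma$ are the ports of its non-heir children. Every edge leaving $V(\sigma)$ is incident to an exit or to $p(\sigma)$.

**Lemma 4.1** *If $\sigma$ has height $r\ge1$, then every path inside $V(\sigma)$ from $p(\sigma)$ to an exit has length at least $2^r$.*

**Proof:** For $r=1$, the two ends are distinct vertices on the same side of a blob. For $r>1$, let $\tau_0$ be the heir of $\sigma$, and let the path end at $p(\tau)$.

An edge that leaves a child's subtree at its port also leaves $V(\sigma)$. So the path leaves $V(\tau_0)$ through an exit of $\tau_0$, and last enters $V(\tau)$ through an exit of $\tau$. It therefore contains two disjoint subpaths, each of length at least $2^{r-1}$. ∎

Consider a present link of a node $\tau$ of height $R$. Any other path from $p(\tau)$ to $x_\tau$ leaves $V(\tau)$ through an exit, so it is longer than $2t-1$. Thus **every $(2t-1)$-spanner contains all the present links of height $R$.**

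## 4.3 The Analysis

We define a patch for every node except the root. At height $0$ it is the patch $C(\tau)$ of Section 3.2. At greater heights, $C(\sigma)$ is the union of:

- the vertices of $X_\sigma$;
- the patches $C(\tau)$ of all the children $\tau$;
- for each active child $\tau$, the patch $C(x_\tau)$ and the link of $\tau$, taken as an open pair.

By induction, $p(\sigma)\in C(\sigma)$, and every endpoint of an open pair lies in $C(\sigma)$ or among the anchors of the parent of $\sigma$. At height $r$, the patch has at most $4d^r$ vertices. We write $C(\sigma)-\tau$ for the patch that $\sigma$ would have if its child $\tau$ were inactive.

When the link of $\tau$ is absent, define

$$\beta_\tau=\beta(C(\tau),p(\tau),x_\tau),\qquad\gamma_\tau=\beta(C(x_\tau),x_\tau,p(\tau)).$$

For $0\le r\le R$, let $\epsilon_r$ be the expectation of $\beta_\tau$ for a uniformly random non-heir $\tau$ of height $r$, given that its link is absent. Further conditioning on whether $\tau$ is active affects neither the graph nor these two patches. Given that the link is absent, $p(\tau)$ and $x_\tau$ are interchangeable with spare vertices of their blobs. So Lemma 3.4 gives

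$$\epsilon_0=O(\eta),\qquad\mathbb E[\gamma_\tau\mid\text{link absent}]=O(\eta)\ \text{ at every height}.\tag{3}$$

Here and below, the hidden constants are absolute.

**Lemma 4.2** *Let $\tau$ be a uniformly random non-heir of height $r\le R$, and let $\sigma$ be its parent. Then:*

1. *Given that $\tau$ is active, its link is used with probability at most $\epsilon_r+O(\eta)$.*
2. *Given that $\tau$ is inactive, the expectation of $\beta(C(\sigma),p(\tau),x_\tau)$ is at most $\epsilon_r+O(\eta)$.*

**Proof:** Let $\rho$ be the parent of $\sigma$. Hide the open pairs of the patches of all $d$ children of $\rho$. Let $\nu^1$ be obtained from $\nu$ by silencing $X_\rho$. Let $\nu^0$ be obtained by silencing $X_\rho$ and the anchors of all the children of $\rho$. Each anchor lies in at most $\kappa$ hidden pairs, so Lemma 3.1 gives

$$\mathbb E\,KL(\nu\|\nu^1)=O(mk),\qquad\mathbb E\,KL(\nu\|\nu^0)=O(dmk).$$

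The distribution $\nu^1$ is a product over the $d$ children of $\rho$, and $\nu^0$ is a product over its $d^2$ grandchildren.

For active $\tau$, let $P$, $P^1$ and $P^0$ be the distributions of its link under $\nu$, $\nu^1$ and $\nu^0$. By superadditivity, both $KL(P\|P^1)$ and $KL(P\|P^0)$ have expectation $O(mk/d)$, when counted as zero for inactive $\tau$.

Let $\mathcal E$ be the event that $\tau$ is active and its link is absent. It has probability $\eta/2$. Since $mk/(\eta d)\le\eta^2$, Pinsker's inequality gives

$$\mathbb E[TV(P,P^1)+TV(P,P^0)\mid\mathcal E]=O(\eta).\tag{4}$$

On $\mathcal E$, put

$$a=a(C(\tau),p(\tau),x_\tau),\quad a'=a(C(\sigma)-\tau,p(\tau),x_\tau),\quad c=a(C(x_\tau),x_\tau,p(\tau)).$$

Since $X_\rho$ is silenced in both distributions, the test of $x_\tau$ contributes the separate factor $c$. Hence $P^0$ has odds $ac$, and $P^1$ has odds $a'c$.

By (1), the bias of $P$ is at most $\beta_\tau+\gamma_\tau+2TV(P,P^0)$. Part 1 follows from (3), (4) and Lemma 3.3.

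Again by (1),

$$\delta(a')\le\delta(a'c)+\gamma_\tau\le\beta_\tau+2\gamma_\tau+2TV(P^0,P^1).$$

So $\mathbb E[\delta(a')\mid\mathcal E]\le\epsilon_r+O(\eta)$. The joint distribution of the graph and $C(\sigma)-\tau$ is the same given $\mathcal E$ as it is given that $\tau$ is inactive. In the latter case $C(\sigma)-\tau=C(\sigma)$. This proves Part 2. ∎

The next lemma moves this guarantee to the port of $\sigma$, and to a partner one level higher.

**Lemma 4.3** *For $r<R$, $\epsilon_{r+1}\le\epsilon_r+O(\eta)$. Consequently, $\epsilon_R=O(R\eta)$.*

**Proof:** Start with Part 2 of Lemma 4.2. Condition also on $\sigma$ being a non-heir whose link is absent. This event has probability $1-O(\eta)$, so the expectation changes by $O(\eta)$.

Now neither $p(\tau)$ nor $p(\sigma)$ has a present link. The subtree of $\tau$ is therefore interchangeable with the subtree of the heir of $\sigma$, where each subtree is moved together with the partners of its root's children. This exchange preserves $C(\sigma)$ and swaps the two ports. Hence

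$$\mathbb E\,\beta(C(\sigma),p(\sigma),x_\tau)\le\epsilon_r+O(\eta).$$

The vertices $x_\tau$ and $x_\sigma$ are interchangeable with the spare vertices of their respective blobs. Each of these blobs has at least $N=\lfloor bd^{r+1}/2\rfloor$ spare vertices. None of them is in $C(\sigma)$, is adjacent to it, or lies in one of its open pairs. By Lemma 3.2, replacing $x_\tau$ with $x_\sigma$ changes the expectation by

$$O\big(\sqrt{|C(\sigma)|\,\kappa/N}\big)=O\big(\sqrt{\kappa/b}\big)=O(\eta).$$

Finally, remove the conditioning on $\tau$ being inactive, which costs at most $\eta$. The resulting expectation is $\epsilon_{r+1}$. ∎

We summarize the section with the following theorem.

**Theorem 4.4** *Let $1\le t\le n$ and $R=\lceil\log2t\rceil$. For every algorithm that constructs $(2t-1)$-spanners, the message complexity plus the size of the spanner is*

$$\Omega\left(\frac{n^{1+1/(2R+10)}}{R^{7/2}\log n}\right).$$

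**Proof:** Assume (2). Let $A=\eta d(d-1)$ be the expected number of active nodes of height $R$. By Chernoff's bound, at least $A/3$ of their links are present with probability $1-o(1)$. When the algorithm succeeds, it uses all of them. So it uses at least $A/6$ such links in expectation.

By Lemmas 4.2 and 4.3, it uses only $O(R\eta)A=O(c_0)A$ of them. For small $c_0$ this is a contradiction.

Thus (2) fails, and $k=\Omega(\sqrt d/R^{5/2})$. The theorem follows, since $k=O(R(1+M/n)\log n)$ and a spanner of a connected graph has at least $n-1$ edges. ∎

# 5 Broadcast

In the broadcast problem, a source holds a bit that every vertex must output. Theorem 4.4 does not directly constrain the time of a broadcast, because its hard graph has large diameter. We now hide the edges of a long fast route.

## 5.1 The Construction

Set

$$R=\lfloor\tfrac12\sqrt{\log n}\rfloor,\quad d=2^{\lfloor R/2\rfloor},\quad\eta=\log^{-4}n,\quad s=\lceil\log^2n\rceil,\quad N=d^{R+5},\quad\kappa=2d^2.$$

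A *segment* has three parts.

1. There is a *ground* node $g$ of height $R+1$, with its own blob. It has $dN$ children, called *tails*, none of which is an heir. Each tail is a subtree of height $R$, built as in Section 4.1.
2. There are $d$ further blobs, the *stations*, and $N$ tails are assigned to each. Every tail has its partner in the $U$-side of its station. The first $d$ tails of each station are *eligible*: each is active with probability $\eta$, and its link is then present with probability $1/2$. The other tails are inactive.
3. The stations are arranged in a row. Between the $U$-sides of consecutive stations there are $s$ *bridges*. These are pairs of otherwise unassigned vertices, each an edge with probability $1/2$.

Take $2^R$ segments. Join the last station of each to the first station of the next by one edge between unassigned vertices. The source is an unassigned vertex of the very first station. None of these endpoints counts as spare.

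There are $n^{1/4+o(1)}$ blobs. Divide the vertices equally among $R+2$ classes, namely the heights $1,\dots,R+1$ and the stations, and equally within each class. Every side then has at least $\sqrt n$ vertices, of which at most $n^{1/8+o(1)}$ have assigned roles. Ground anchors are never declared heavy. This is harmless, since they belong to no patch.

Except with probability $n^{-\omega(1)}$, the following hold. Every blob has diameter at most $3$. Every node of height $1,\dots,R$ has a child with a present link. Every station has a present link, and consecutive stations have a present bridge. By induction, a subtree of height $r$ then has diameter $O(2^r)$. So the graph has diameter $O(d\,2^R)$.

## 5.2 The Analysis

Define $k$ and $m$ as in Section 4.1, counting the stations as one more class. Suppose that $k\le2^{R/5}$, so that (2) holds for large $n$. In each segment, call stations $2j-1$ and $2j$ *mates*.

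**Lemma 5.1** *A uniformly random bridge between mates is used with probability $O(R\eta)$.*

**Proof:** The proofs of Lemmas 4.2 and 4.3 apply inside the tails. A ground has more than $d$ children, which does not weaken the estimates, and all pools of spare vertices are large enough for Lemma 3.2. Thus $\mathbb E\,\beta_\tau=O(R\eta)$ for a random tail with an absent link. An eligible tail with an absent link is interchangeable with an ineligible one, so the same bound holds for eligible tails. Lemma 3.4 gives $\mathbb E\,\gamma_\tau=O(\eta)$ for them.

For a station $S$, let $C(S)$ consist of its anchors and, for each of its active tails $\tau$, the patches $C(\tau)$ and $C(x_\tau)$ and the link of $\tau$ as an open pair. The open pairs lead out of $C(S)$ only to $X_g$.

Hide the open pairs of all $d$ such patches in a segment. Let $\nu^1$ silence $X_g$, and let $\nu^0$ silence the anchors of the stations as well. These distributions are products over the stations and over the active tails, respectively. Hence (4) holds, by the same calculation, for a random eligible tail $\tau$ with station $S$.

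Let $a$ and $c$ be as in Lemma 4.2. The link has odds $ac$ under $\nu^0$, and odds $ac'$ under $\nu^1$, where

$$c'=a\big((C(S)-\tau)\cup C(x_\tau),\,x_\tau,\,p(\tau)\big).$$

By (1), $\delta(c')\le\gamma_\tau+2\beta_\tau+2TV(P^0,P^1)$. As in Lemma 4.2, it follows that

$$\mathbb E\big[\beta(C(S)\cup C(x_\tau),x_\tau,p(\tau))\mid\tau\text{ inactive}\big]=O(R\eta).$$

Fix $i\le s$, and let $yy'$ be the $i$th bridge from $S$ to its mate, with $y$ in $S$. Condition on its absence, which at most doubles the expectation. Then $x_\tau$ is interchangeable with $y$. Moreover, $p(\tau)$ is interchangeable with the ports of the $N-d$ ineligible tails of $S$, and $y'$ with the spare vertices of its station.

The patch has $O(d^{R+1})$ vertices, so Lemma 3.2 replaces $p(\tau)$ with $y'$ at a cost of $O(\sqrt{d^{R+1}\kappa/N})=O(\eta)$. Removing the conditioning on $\tau$ costs $\eta$. We obtain, on average over $S$,

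$$\mathbb E\big[\beta(C(S)\cup C(y),y,y')\mid yy'\text{ absent}\big]=O(R\eta).\tag{5}$$

Finally, hide the $i$th bridges of all $d/2$ pairs of mates in a segment, together with the open pairs of the patches in (5). Silence $X_g$. The resulting distribution is a product over the pairs of mates. The odds of an absent bridge are the product of two ratios, each controlled by (5).

By Lemma 3.1 and superadditivity, passing to $\nu$ changes the bias by $O(\sqrt{mk/d})=O(\eta)$ on average. Lemma 3.3 completes the proof. ∎

**Theorem 5.2** *Let $n$ be large and $F=2^{\sqrt{\log n}/20}$. No algorithm broadcasts in every connected $n$-vertex graph within $F\cdot Diam$ rounds using at most $F\cdot n$ messages.*

**Proof:** Suppose that such an algorithm exists. Run it on our graph with both values of the source bit in parallel, using the same random string. Stop after $T=O(Fd\,2^R)$ rounds. For this combined algorithm, $k=O(RF\log n)\le2^{R/5}$.

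Both executions succeed with probability at least $1/3-o(1)$. In that case a vertex of the very last station has different outputs in the two executions. A difference can spread only along an edge that carries a message in at least one of them. So this vertex is joined to the source by a path of at most $T$ used edges.

By Lemma 5.1, a random pair of mates has a used bridge with probability $O(sR\eta)=o(1)$. Hence, with probability $1-o(1)$, at least half of the segments contain mates with no used bridge.

A path of used edges can cross such a segment only through its ground. On the way it traverses a tail from the port to an exit, which takes at least $2^R$ edges by Lemma 4.1. Therefore $T\ge4^R/2$. But $T=O(2^{1.6R})$, a contradiction. ∎

# 6 Open Questions

1. What is the message complexity of sparse spanners? We do not know whether constant stretch can be achieved with $n^{1+\epsilon}$ short messages, or whether the lower bound can be raised to $n^{2-o(1)}$.

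2. Does a BFS tree require $n^{2-o(1)}$ messages in dense graphs?

3. Can the factor $2^{\Omega(\sqrt{\log n})}$ in Theorem 5.2 be made polynomial in $n$?

# References

[1] K. J. Ahn, S. Guha, and A. McGregor. Analyzing graph structure via linear measurements. In *Proc. SODA*, 2012.

[2] S. Assadi, G. Kol, and R. Oshman. Lower bounds for distributed sketching of maximal matchings and maximal independent sets. In *Proc. PODC*, 2020.

[3] B. Awerbuch, O. Goldreich, D. Peleg, and R. Vainish. A trade-off between information and communication in broadcast protocols. *J. ACM*, 37(2), 1990.

[4] Z. Bar-Yossef, T. S. Jayram, R. Kumar, and D. Sivakumar. An information statistics approach to data stream and communication complexity. *J. Comput. Syst. Sci.*, 68(4), 2004.

[5] S. Bitton, Y. Emek, T. Izumi, and S. Kutten. Message reduction in the LOCAL model is a free lunch. In *Proc. DISC*, 2019.

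[6] Y. Chen, S. Khanna, and H. Li. On weighted graph sparsification by linear sketching. In *Proc. FOCS*, 2022.

[7] M. Elkin. A near-optimal distributed fully dynamic algorithm for maintaining sparse spanners. arXiv preprint, November 2006.

[8] A. Filtser, M. Kapralov, and N. Nouri. Graph spanners by sketching in dynamic streams and the simultaneous communication model. In *Proc. SODA*, 2021.

[9] M. Ghaffari and F. Kuhn. Distributed MST and broadcast with fewer messages, and faster gossiping. In *Proc. DISC*, 2018.

[10] R. Gmyr and G. Pandurangan. Time-message trade-offs in distributed algorithms. In *Proc. DISC*, 2018.

[11] T. Izumi, N. Kitamura, and T. Masuzawa. Beating quadratic time–message trade-off in distributed minimum spanning tree construction. arXiv:2608.30299, 2026.

[12] V. King, S. Kutten, and M. Thorup. Construction and impromptu repair of an MST in a distributed network with $o(m)$ communication. In *Proc. PODC*, 2015.

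[13] J. Nelson and H. Yu. Optimal lower bounds for distributed and streaming spanning forest computation. In *Proc. SODA*, 2019.

[14] A. A. Razborov. On the distributional complexity of disjointness. *Theoret. Comput. Sci.*, 106(2), 1992.

[15] P. Robinson. Being fast means being chatty: the local information cost of graph spanners. In *Proc. SODA*, 2021.

[16] P. Robinson. Distributed sketching lower bounds for $k$-edge connected spanning subgraphs, BFS trees, and LCL problems. In *Proc. DISC*, 2023.
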